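# The unstable phase is never created: sharp-interface limits of viscous forward–backward diffusion and nonmonotone fast reactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the viscous regularization of $\partial_tu=\Delta F(u)$ and the related fast-reaction system, for smooth cubic-like $F$, in any dimension. We prove that the limiting fraction of the unstable phase is nonincreasing in time. For arbitrary bounded data in the stable phases, $u^\varepsilon$ itself converges strongly along subsequences. The limit solves the forward–backward equation in distributions and obeys the relay hysteresis law at almost every point. For rough data in the unstable zone, including almost every Brownian perturbation of any datum, the limit is carried by the two stable branches. No linear independence condition on the branches of $F^{-1}$ is needed.

## 1. Introduction

### 1.1. Setting

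Let $\Omega\subset\mathbb R^d$ be a smooth bounded domain, $\Omega_T=(0,T)\times\Omega$ and $\kappa\in\{0,1\}$. Consider

$$
\varepsilon\,\partial_tu^\varepsilon=v^\varepsilon-F(u^\varepsilon),\qquad \partial_t(u^\varepsilon+\kappa v^\varepsilon)=\Delta v^\varepsilon,\qquad \partial_nv^\varepsilon|_{\partial\Omega}=0. \tag{1}
$$

For $\kappa=0$ this is the viscous equation $\partial_tu=\Delta(F(u)+\varepsilon\partial_tu)$ of Novick-Cohen and Pego [NP]. For $\kappa=1$ it is the fast-reaction system of [PS, S]. The data are $u_0\in L^\infty(\Omega)$ and, if $\kappa=1$, $v_0\in L^\infty(\Omega)$. If $\kappa=0$, we write $v_0=F(u_0)$. We assume throughout:

**(H)** $F\in C^2(\mathbb R)$, $F(\pm\infty)=\pm\infty$, and $F'$ has exactly two zeros $\alpha_+<\beta_-$, both simple.

The model case is $F(u)=u^3-u$. Put $f_+=F(\alpha_+)$ and $f_-=F(\beta_-)$. Let $S_1,S_2,S_3$ be the inverses of $F$ on $(-\infty,\alpha_+]$, $[\alpha_+,\beta_-]$ and $[\beta_-,\infty)$. Set $\alpha_-=S_1(f_-)$ and $\beta_+=S_3(f_+)$.

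Solutions of (1) are global and uniformly bounded, since the rectangles $[m,m']\times[F(m),F(m')]$ with $m\le\alpha_-$ and $m'\ge\beta_+$ are invariant. If $G'=g\circ F$ and $\Phi'=g$, they satisfy

$$
\partial_t\big(G(u)+\kappa\Phi(v)\big)=\Delta\Phi(v)-g'(v)|\nabla v|^2-\tfrac1\varepsilon\big(g(v)-g(F(u))\big)\big(v-F(u)\big). \tag{2}
$$

In particular,

$$
\iint_{\Omega_T}|\nabla v^\varepsilon|^2+\varepsilon^{-1}\big(v^\varepsilon-F(u^\varepsilon)\big)^2\le C. \tag{3}
$$

A *limit measure* is a Young measure $\mu=(\mu_{t,x})$ generated by $u^\varepsilon$ along a sequence $\varepsilon\to0$. We write $\langle h\rangle=\int h\,d\mu_{t,x}$.

Following Plotnikov, an *entropy solution* is a pair $(\mu,v)$ with $v\in L^\infty(\Omega_T)\cap L^2(0,T;H^1(\Omega))$ and $\mu_{t,x}$ a probability measure on $F^{-1}(v(t,x))$, such that

$$
\partial_t\big(\langle G\rangle+\kappa\Phi(v)\big)\le\Delta\Phi(v)-g'(v)|\nabla v|^2 \tag{4}
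$$

in distributions for every nondecreasing $g\in C^1$. It *has data* $(u_0,v_0)$ if (4) holds on $[0,T)\times\Omega$ with initial value $G(u_0)+\kappa\Phi(v_0)$. If $v^\varepsilon$ converges strongly, then by lower semicontinuity the limit is such a solution.

### 1.2. Previous results

Plotnikov [P1] ($\kappa=0$) and Perthame and Skrzeczkowski [PS] ($\kappa=1$) proved that $v^\varepsilon$ is strongly precompact and that $\mu=\sum_i\lambda_i\delta_{S_i(v)}$. They need a nondegeneracy condition on the functions $S_i'+\kappa$. This condition fails for the cubic when $\kappa=0$, because $S_1+S_2+S_3=0$. Skrzeczkowski [S] gave other criteria for compactness. One of them *assumes* that $\mu$ does not charge $(\alpha_+,\beta_-)$, a property observed numerically.

These results do not determine the weights. Plotnikov showed that they have locally bounded variation in time, that $\lambda_1$ is nondecreasing on time intervals where $\operatorname{ess\,sup}v<f_+$, and that the symmetric statement holds for $\lambda_3$ (see [T, Theorem 2.2]). For $d\le3$ and stable data with $F(u_0)\in H^1$, he proved the existence of entropy solutions exhibiting hysteresis [P2]. Terracina [T, §2] asks whether stable data lead to a distributional solution of $\partial_tu=\Delta F(u)$.

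Evans and Portilheiro [EP] derived a hysteretic free boundary problem for the limit, assuming a smooth interface. Related models are studied in [V, MTT]. Rigorous derivations are known in one dimension:

- for (1) with standing interfaces [Sm];
- for lattice and time-discrete models with piecewise linear $F$ and one interface [HH1, HH2, HJ].

The sharp-interface limit of the viscous equation is described as open in [HH2, GHJ, HJ].

### 1.3. New results

Define the phase fractions

$$
\lambda_1=\mu((-\infty,\alpha_+))+\tfrac12\mu(\{\alpha_+\}),\quad \lambda_3=\mu((\beta_-,\infty))+\tfrac12\mu(\{\beta_-\}),\quad \lambda_2=1-\lambda_1-\lambda_3 .
$$

Thus mass at a turning point is shared equally by the two branches that meet there. Statements about functions of time are understood up to null sets.

**Theorem A.** *Let $\mu$ be a limit measure or an entropy solution. For almost every $x$:*

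*(a) The unstable fraction $\lambda_2(\cdot,x)$ is nonincreasing on $(0,T)$.*

*For an entropy solution we also have, for almost every $x$:*

*(b) $\lambda_1(\cdot,x)$ is nondecreasing on every interval on which $v(\cdot,x)\le f_+$, and $\lambda_3(\cdot,x)$ is nondecreasing on every interval on which $v(\cdot,x)\ge f_-$.*

*(c) Let $\tau(x)=\sup\{t\le T: f_-\le v(\cdot,x)\le f_+\text{ a.e. on }(0,t)\}$. For almost every $t>\tau(x)$, either $\lambda_1(t,x)=1$ or $\lambda_3(t,x)=1$.*

Put

$$
E_1=\{u_0<\alpha_+,\ v_0<f_+\},\qquad E_3=\{u_0>\beta_-,\ v_0>f_-\},\qquad E_2=\Omega\setminus(E_1\cup E_3).
$$

When $v_0=F(u_0)$, the set $E_2$ is just $\{\alpha_+\le u_0\le\beta_-\}$.

**Theorem B (sharp-interface limit).** *Suppose $|E_2|=0$. Every sequence $\varepsilon\to0$ has a subsequence along which*

$$
u^\varepsilon\to u,\qquad v^\varepsilon\to v=F(u)\qquad\text{in }L^p(\Omega_T)\text{ for all }p<\infty .
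$$

*The limit is an entropy solution with data $(u_0,v_0)$. Every entropy solution with these data has the form $(\delta_u,F(u))$ and satisfies:*

*(i) $u\notin[\alpha_+,\beta_-]$ almost everywhere, and $\partial_t(u+\kappa F(u))=\Delta F(u)$ in distributions.*

*(ii) For almost every $x$, the phase $\lambda=\mathbf 1_{\{u>\beta_-\}}$ starts from $\mathbf 1_{E_3}(x)$ and switches finitely many times. If $(t_j,t_{j+1})$ is a maximal interval of constancy, then*

$$
t_{j+1}=\begin{cases}\sup\{t\le T: v(\cdot,x)\le f_+\text{ a.e. on }(t_j,t)\}&\text{if }\lambda=0\text{ there},\\ \sup\{t\le T: v(\cdot,x)\ge f_-\text{ a.e. on }(t_j,t)\}&\text{if }\lambda=1\text{ there}.\end{cases}
$$

Part (ii) is the relay law. It determines the phase from the history of $v$, and so closes the limit system. Across a smooth interface, (i) and (ii) give the Stefan condition and the flow rule of [EP]. No regularity of the initial phases is assumed.

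Constant data in $(\alpha_+,\beta_-)$ with $v_0=F(u_0)$ are stationary, so some hypothesis is needed to remove an unstable phase that is present initially. Call the data *rough* if, for some $\vartheta\in(0,1)$,

$$
\lim_{h\to0}h^{-d}\,\big|\{(x,y)\in E_2\times E_2:\ |x-y|<h,\ |u_0(x)-u_0(y)|\le h^\vartheta\}\big|=0. \tag{R}
$$

**Theorem C (unstable data).** *Assume (R), and if $\kappa=1$ assume that $v_0$ is Lipschitz. Then every limit measure satisfies $\mu_{t,x}((\alpha_+,\beta_-))=0$ almost everywhere. Along the generating sequence $v^\varepsilon\to v$ strongly in $L^2(\Omega_T)$. Hence $(\mu,v)$ is an entropy solution carried by $S_1(v)$ and $S_3(v)$.*

*For every $u_*\in L^\infty(\Omega)$ and $\sigma\neq0$, condition (R) holds almost surely for $u_0(x)=u_*(x)+\sigma\mathcal B(x_1)$, where $\mathcal B$ is a two-sided Brownian motion.*

We do not prove uniqueness for the limit problem, so convergence is along subsequences. Piecewise linear $F$ is not covered, because Lemma 1 uses that $F'$ vanishes at the turning points.

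### 1.4. Idea of the proof

The difficulty is that mass can slide from branch 1 to branch 2 at $v=f_+$ without dissipation. We exclude this in three steps.

1. Crossing $\alpha_+$ in a cube of side $\rho$ requires an overshoot $(v-f_+)_+$ of at least a fixed power of $\rho$ (Lemma 1).
2. The overshoot is a subsolution, and it vanishes outside phase 3. It is therefore smaller than any given power of $\rho$ in nearly all cubes that contain other phases throughout a time interval (Lemma 2).
3. Near a typical point, at every time, one of the two overshoots at $f_\pm$ is negligible (Lemma 3). This lets us treat one threshold at a time, although $v$ has no known continuity in time.

Lemma 2 is in the spirit of De Giorgi's growth lemmas and of mean porosity [KR]. Theorem A(a) is analogous to the nonincrease of the mushy region in the Stefan problem [GZ].

## 2. Notation and a local energy inequality

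Fix a finite union $\Omega'\subset\Omega$ of closed dyadic cubes. Such sets exhaust $\Omega$. Let $\rho$ be a small dyadic number. A *cell* is a dyadic cube of side $\rho$ in $\Omega'$.

In Sections 2–4, a *solution* is either an entropy solution or a pair $(\delta_{u^\varepsilon},v^\varepsilon)$ with $\varepsilon\le\rho^2$. Constants may depend on $F,\Omega,\Omega',T$, the uniform bounds and the bound (3). They never depend on $\rho$ or $\varepsilon$. The symmetry $(u,v,F)\mapsto(-u,-v,-F(-\,\cdot))$ exchanges the two thresholds, so we usually treat only one.

Let $U=\langle\mathrm{id}\rangle+\kappa v$. Taking $g=\pm1$ gives $\partial_tU=\Delta v$. By approximation we may also use $g=(\cdot-k)_+$ in (2) and (4). After dropping the dissipation, we may use $g=\mathbf 1_{(k,\infty)}$.

A time is *regular* if it is a Lebesgue point of $t\mapsto\langle h\rangle(t)\in L^1(\Omega)$ for every continuous $h$. Almost every time is regular, and every time is regular if $\varepsilon>0$. The entropy inequalities can be integrated between regular times.

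Define the overshoots and their associated densities by

$$
P^\pm=(\pm(v-f_\pm))_+,\qquad p^\pm=\langle(\pm(F-f_\pm))_+\rangle,
$$

$$
H^\pm=(P^\pm)^2+(p^\pm)^2,\qquad D^\pm=|\nabla P^\pm|^2+\rho^{-2}(P^\pm-p^\pm)^2 .
$$

For entropy solutions $P^\pm=p^\pm$. For both kinds of solution,

$$
p^+>0\ \Longrightarrow\ \mu=\delta_\xi\text{ with }\xi>\beta_+. \tag{5}
$$

For a cube $Q$ of side $R$, with concentric double $2Q$, and times $a\le b$, put

$$
M^\pm(Q;a,b)=\int_{a-2R^2}^b\int_{2Q}H^\pm .
$$

We use this notation only when the cylinder lies in $\Omega_T$. Note that $M^\pm$ is increasing in $Q$. For either sign,

$$
\sup_{\substack{t\in[a-R^2,b]\\ t\text{ regular}}}\int_Q(p^2+\kappa P^2)(t)+\int_{a-R^2}^b\int_QD\le CR^{-2}M(Q;a,b). \tag{6}
$$

To prove (6), take $g=(\cdot-f_+)_+$, with $G$ and $\Phi$ vanishing at $-\infty$. Since $F'>0$ on $[\beta_+,\infty)$, the entropy $\mathcal E=\langle G\rangle+\kappa\Phi(v)$ is comparable to $p^2+\kappa P^2$. It satisfies $\partial_t\mathcal E\le\operatorname{div}(P\nabla P)-D$. Testing with the square of a standard cutoff and using Young's inequality gives (6).

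We also use the following consequence of Rellich's theorem. On a fixed cube,

$$
w\ge0,\quad\|w\|_{H^1}\le\Lambda,\quad\|w\|_{L^2}\ge\Lambda^{-1}\quad\Longrightarrow\quad\int w\ge c_\Lambda,\quad|\{w>0\}|\ge c_\Lambda . \tag{7}
$$

Finally we regularize the phase fractions. Put $s=\rho^6$ and

$$
J^+=(S_1(f_+-s),S_2(f_+-s)),\qquad J^-=(S_2(f_-+s),S_3(f_-+s)).
$$

By (H), both intervals have length comparable to $\rho^3$, and they are asymptotically symmetric about $\alpha_+$ and $\beta_-$ respectively. Set

$$
\chi^+_\rho(\xi)=\frac{|J^+\cap(-\infty,\xi)|}{|J^+|},\qquad\chi^-_\rho(\xi)=\frac{|J^-\cap(\xi,\infty)|}{|J^-|}.
$$

Fix $\varphi\in C_c^\infty((0,1)^d)$ with $0\le\varphi\le2$ and $\int\varphi=1$. Constants may depend on $\varphi$. Let $\varphi_q$ be its rescaling to the cell $q$, with integral one, and define

$$
X_q^\pm(t)=\int\langle\chi_\rho^\pm\rangle(t,x)\,\varphi_q(x)\,dx,\qquad X^\pm_\rho=\sum_qX_q^\pm\mathbf 1_q .
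$$

For a fixed Young measure and almost every $t$,

$$
X_\rho^+(t)\to1-\lambda_1(t),\qquad X_\rho^-(t)\to1-\lambda_3(t)\qquad\text{in }L^1(\Omega')\text{ as }\rho\to0. \tag{8}
$$

Indeed, $\langle\chi^\pm_\rho\rangle$ converge boundedly to these limits. The averaging operators are uniformly bounded on $L^1$ and converge strongly to the identity.

## 3. Three lemmas

Call a cell $q$ *$\pm$quiet on $[a,b]$* if $M^\pm(q;a,b)\le\rho^{d+12}$. Call it *quiet* if this holds for both signs.

**Lemma 1.** *If $q$ is $\pm$quiet on $[a,b]$, then $X_q^\pm(t')\le X_q^\pm(t)+C\rho$ for all regular times $a\le t<t'\le b$.*

*Proof.* Take the sign $+$. By Cauchy–Schwarz and (6),

$$
\frac1{|q|}\int_a^b\int_qP\le C\rho^6,\qquad\frac1{|q|}\int_q(p+\kappa P)(t)\le C\rho^5. \tag{9}
$$

Use $g=\mathbf 1_{(k,\infty)}$ with $k=f_+-s$. Then

$$
G(\xi)=|J^+|\chi_\rho^+(\xi)+(\xi-S_3(k))_+,\qquad \Phi(v)=(v-k)_+\le s+P.
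$$

Therefore

$$
0\le\langle G\rangle+\kappa\Phi(v)-|J^+|\langle\chi_\rho^+\rangle\le C(s+p+\kappa P).
$$

Test the entropy inequality with $\varphi_q$. Since $|\Delta\varphi_q|\le C\rho^{-2}|q|^{-1}$, (9) gives

$$
|J^+|\big(X_q^+(t')-X_q^+(t)\big)\le C\rho^5+C\rho^{-2}\rho^6 .
$$

Divide by $|J^+|\ge c\rho^3$. ∎

**Lemma 2.** *Given $K,\delta>0$, there are $\gamma\in(0,1)$ and $C$ with the following property, for either sign. Let $Q_0\subset\Omega'$ be a dyadic cube of side $r\ge\rho$. Let $\mathcal A$ be a family of cells in $Q_0$ such that*

$$
|q\cap\{p(t)=0\}|\ge\delta|q|\qquad\text{for all }q\in\mathcal A\text{ and a.e. }t\in(a-r^2,b). \tag{10}
$$

*Then the cells $q\in\mathcal A$ with $M(q;a,b)>(\rho/r)^KM(Q_0;a,b)$ have total volume at most $C(\rho/r)^\gamma|Q_0|$.*

*Proof.* Write $M(Q)=M(Q;a,b)$. Fix $\eta\in(0,1)$ with

$$
4^{-d}\log(1/\eta)>(K+1)\log4.
$$

We will choose $L\ge2$ large and $\gamma$ small, with $\sigma:=(K+1)\gamma\le\frac12$. We claim that every dyadic cube $Q\subset Q_0$ of side $R=2^h\rho$, $h\ge0$, satisfies

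$$
2^{-(d-\sigma)h}\sum_{q\in\mathcal A,\ q\subset Q}M(q)^\gamma\le2^LM(Q)^\gamma. \tag{11}
$$

For $Q=Q_0$, this gives the lemma by Chebyshev's inequality.

If $h\le L$, (11) follows from $M(q)\le M(Q)$. For $h>L$ we use induction on $h$. It suffices to cover the cells of $\mathcal A$ in $Q$ by disjoint dyadic subcubes $Q_i$, of sides $2^{-j_i}R$ with $1\le j_i\le h$, such that

$$
\sum_i2^{-(d-\sigma)j_i}M(Q_i)^\gamma\le M(Q)^\gamma. \tag{12}
$$

Let $Q_*$ be a dyadic subcube of side $R/4$ touching the centre of $Q$. Then $2Q_*\subset Q$.

*Case 1: $M(Q_*)\le\eta M(Q)$.* Use all $4^d$ subcubes of side $R/4$. The left side of (12) is at most

$$
4^{(K+1)\gamma}\big(1-4^{-d}(1-\eta^\gamma)\big)M(Q)^\gamma .
$$

The prefactor equals $1$ at $\gamma=0$ and has negative derivative there. So (12) holds for small $\gamma$.

*Case 2: $M(Q_*)>\eta M(Q)$.* By (6),

$$
R^2\int_{a-R^2}^b\int_QD<C\eta^{-1}\int_{a-R^2}^b\int_QH .
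$$

Hence there is a time $t$ at which (10) holds and $R^2\int_QD<C\eta^{-1}\int_QH$. We have $H\le3P^2+2\rho^2D$ and $\rho\le2^{-L}R$. For large $L$ it follows that $R^2\int_QD<\Lambda\int_QP^2$, with $\Lambda$ independent of $L$.

Rescale $Q$ to the unit cube. Put $w=P(t)/\|P(t)\|_2$ and $\tilde w=p(t)/\|P(t)\|_2$. Then

$$
\|w\|_2=1,\qquad\int|\nabla w|^2+4^h\int(w-\tilde w)^2\le\Lambda .
$$

By (7), $\int w\ge2c_0$ for some $c_0>0$. Let $w_j$ be the function obtained by averaging $w$ on dyadic cubes of side $2^{-j}$. Poincaré's inequality gives $\|w-w_j\|_2^2\le C4^{-j}$.

Select the maximal dyadic cubes, of generation $j\le h$, on which $w_j<c_02^{-j/2}$. The unit cube is not selected. Let $\pi_j$ be the total volume selected in generation $j$. On these cubes $w_{j-1}-w_j\ge(\sqrt2-1)c_02^{-j/2}$, so

$$
\pi_j\le C2^{-j}.
$$

Splitting $\int w$ between the selected cubes and their complement gives $2c_0\le c_0+(1-\sum\pi_j)^{1/2}$. Thus $\sum\pi_j\le1-c_0^2$.

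Complete the cover by adding the cells of $\mathcal A$ not yet covered. On such a cell $w_h\ge c_02^{-h/2}$, while $\tilde w$ vanishes on at least a fraction $\delta$ of it. Their total volume $\pi'$ therefore satisfies

$$
\delta c_0^2\,2^{-h}\pi'\le\int(w_h-\tilde w)^2\le C4^{-h}.
$$

For this cover,

$$
\sum_i2^{-(d-\sigma)j_i}=\sum_j\pi_j2^{\sigma j}+\pi'2^{\sigma h}\le1-c_0^2+C\sum_{j\ge1}2^{-j}(2^{\sigma j}-1)+C2^{-L/2}.
$$

Here $c_0$ and $C$ do not depend on $L$ or $\gamma$. The right side is at most $1$ for $L$ large and $\gamma$ small. Since $M(Q_i)\le M(Q)$, this proves (12). ∎

For the third lemma, let $Q(x,R)$ be the cube with centre $x$ and side $R$. Extend

$$
\mathfrak g=|\nabla v|+\rho^{-1}\langle|v-F|\rangle
$$

by zero outside $\Omega$, and put

$$
\mathfrak m(t,x)=\sup_{R>0}R^{-d}\int_{Q(x,R)}\mathfrak g(t,y)\,dy,\qquad\mathcal D(x)=\int_0^T\mathfrak m(t,x)^2\,dt .
$$

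By (3) and the Hardy–Littlewood maximal theorem, $\int_\Omega\mathcal D\le C$.

**Lemma 3.** *Let $t_1>0$. Fix $r_0$ with $2r_0^2<t_1$ and $Q(x,2r_0)\subset\Omega$ for all $x\in\Omega'$. For all $N,\Lambda>0$ there is $C$ such that*

$$
\min_\pm M^\pm(Q(x,r);t,t)\le Cr^N
$$

*whenever $x\in\Omega'$, $\mathcal D(x)\le\Lambda$, $t_1\le t<T$ and $\rho\le r\le r_0$.*

*Proof.* Write $M_R^\pm=M^\pm(Q(x,R);t,t)$ and $\eta=4^{-2N}$. Call $R\le r_0$ *bad* if $M^\pm_{R/4}>\eta M_R^\pm$ for both signs. We claim that there are $L,\theta,c>0$, depending on $N$, such that every bad $R\ge L\rho$ satisfies

$$
e:=\int_{t-R^2}^{t-\theta R^2}\mathfrak m(t',x)^2\,dt'\ge c. \tag{13}
$$

Assume this for the moment. For $R=4^jr$, the intervals in (13) have bounded overlap. So the number of bad scales $4^jr\le r_0$ is bounded in terms of $N$ and $\Lambda$. At every other scale, $M^+_{R/4}M^-_{R/4}\le\eta M_R^+M_R^-$. Thus $M_r^+M_r^-\le Cr^{2N}$, which proves the lemma.

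To prove (13), rescale parabolically so that $R=1$ and $t=0$, and let $Q=Q(x,1)$. The quantity $e$ is unchanged, and now $\rho\le1/L$. Divide $P^\pm$ and $p^\pm$ by $(M_1^\pm)^{1/2}$, keeping the same names. The functions $v$ and $U$ are not normalized. The constants below are independent of $L$ once $L$ is large.

*Step 1: good times.* For each sign, badness and (6) give

$$
\int_{-1}^0\int_{\frac12Q}H>\eta,\qquad\operatorname*{ess\,sup}_{(-1,0)}\int_Qp^2+\int_{-1}^0\int_QD\le C.
$$

Since $H\le3p^2+2\rho^2D$, we have $\int_{-1}^0\int_{\frac12Q}p^2\ge\eta/4$ for large $L$. Hence $\int_{\frac12Q}p^2\ge\eta/8$ on a set of times of measure at least $c$. Discard the times close to $0$ and those where $\int_QD$ is large. We obtain $\theta>0$ and sets $T^\pm\subset(-1,-\theta)$ of regular times, with $|T^\pm|\ge\theta$, on which

$$
\int_{\frac12Q}(p^\pm)^2\ge\eta/8,\qquad\int_Q\big((p^\pm)^2+D^\pm\big)\le C .
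$$

At these times $\|P^\pm-p^\pm\|_{L^2(Q)}\le C\rho$. For large $L$, (7) then gives

$$
\|P^\pm\|_{H^1(Q)}\le C,\qquad\int_{\frac12Q}P^\pm\ge c,\qquad|Q\cap\{P^\pm>0\}|\ge c. \tag{14}
$$

Put $\beta=(\beta_-+\beta_+)/2$ and $\widehat U=\beta+\kappa f_-$.

*Step 2: a time at which $U$ is small.* Choose $t_-\in T^-$ with $\int_Q\mathfrak g(t_-)\le(e/\theta)^{1/2}$. The function $(v-f_-)_+$ vanishes on $\{P^->0\}$. By (14) and the $L^1$ Poincaré inequality, $\int_Q(v(t_-)-f_-)_+\le C\sqrt e$.

On bounded sets, $\xi-\beta\le C(F(\xi)-f_-)_+$. Hence $U-\widehat U\le C(v-f_-)_++C\mathfrak g$, and

$$
\int_Q\big(U(t_-)-\widehat U\big)_+\le C\sqrt e. \tag{15}
$$

*Step 3: a time at which $U$ is large.* Take $t_+\in T^+$ and put $w=P^+(t_+)$. Where both $w$ and $p^+(t_+)$ are positive, (5) gives $U(t_+)-\widehat U\ge\beta_+-\beta$. The integral of $w$ over $Q\cap\{p^+(t_+)=0\}$ is at most $C\rho$.

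Let $\psi$ be a smooth cutoff with $\mathbf 1_{\frac12Q}\le\psi\le\mathbf 1_{\frac34Q}$. For large $L$, (14) yields $\int\psi w\,(U(t_+)-\widehat U)\ge c$. Since $\psi w$ is bounded in $H^1$, we can mollify it at a small fixed scale and keep half of this lower bound. This gives $0\le\phi\in C_c^\infty(Q)$ with

$$
\|\phi\|_{C^1}\le C,\qquad\int\phi\,\big(U(t_+)-\widehat U\big)\ge c. \tag{16}
$$

*Step 4: conservation.* From $\partial_tU=\Delta v$,

$$
\Big|\int\phi\,\big(U(t_+)-U(t_-)\big)\Big|\le C\int_{-1}^{-\theta}\int_Q|\nabla v|\le C\sqrt e .
$$

Together with (15) and (16), this gives $c\le C\sqrt e$, which is (13). ∎

## 4. Mixed cells have a quiet past

Call a cell *$\delta$-pure at time $t$* if $\min(X_q^+(t),X_q^-(t))\le\delta$.

**Proposition 4.** *Given $t_1,\delta>0$, there is a function $\omega$ with $\omega(\rho)\to0$ as $\rho\to0$ such that the following holds for every solution and every regular $t_2\in(t_1,T)$. Apart from cells of total volume at most $\omega(\rho)$, every cell is either $\delta$-pure at time $t_2$ or quiet on $[t_1,t_2]$.*

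*Proof.* Take $\gamma$ from Lemma 2, with $K=2(d+13)$ and with $\delta/4$ in place of $\delta$. Choose a dyadic $r$ with $\rho^{\gamma/4}\le r<2\rho^{\gamma/4}$. Partition $[t_1,t_2]$ by points $a_0<\dots<a_n$, with steps at most $r^2$ and $n\le Cr^{-2}$. Then $(n+1)\rho\le1$ for small $\rho$.

Fix $\Lambda$ and discard the cells on which $\mathcal D>\Lambda$ everywhere. Their total volume is at most $C/\Lambda$.

Let $q$ be a remaining cell that is neither $\delta$-pure at $t_2$ nor quiet on $[t_1,t_2]$. Then

$$
M^\pm(q;a_{j-1},a_j)>\rho^{d+13}
$$

for some $j$ and some sign. Take the largest such $j$. By symmetry, suppose the sign is $+$.

Choose $x\in q$ with $\mathcal D(x)\le\Lambda$. Apply Lemma 3 at $(a_j,x)$, with side $2r$ and $N=4(d+14)/\gamma$. For small $\rho$, one of the two quantities in that lemma is at most $\rho^{d+13}$. Their cylinder contains $(a_{j-1}-r^2-2\rho^2,a_j)\times2q$, so it must be the one with sign $-$. Thus

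$$
M^-(q;a_{j-1}-r^2,a_j)\le\rho^{d+13}.
$$

By the maximality of $j$, the cell $q$ is $-$quiet on all of $[a_{j-1}-r^2,t_2]$. Lemma 1 gives

$$
X_q^-(t)\ge X_q^-(t_2)-C\rho\ge\delta/2\qquad\text{for a.e. }t\in(a_{j-1}-r^2,a_j).
$$

By (5), $\langle\chi_\rho^-\rangle=0$ where $p^+>0$. Since $\varphi_q\le2/|q|$, it follows that $|q\cap\{p^+(t)=0\}|\ge\delta|q|/4$ at these times.

Let $Q_0$ be the dyadic cube of side $r$ containing $q$. For small $\rho$ we have $M^+(Q_0;a_{j-1},a_j)\le1$. Also $(\rho/r)^K\le\rho^{d+13}$, because $r\ge\rho^{1/2}$. Hence $q$ is one of the exceptional cells of Lemma 2 for $Q_0$ and $[a_{j-1},a_j]$, where $\mathcal A$ consists of all cells satisfying (10).

Sum over $Q_0$, $j$ and the two signs. The cells under consideration have total volume at most

$$
Cn(\rho/r)^\gamma\le Cr^{-3}\rho^\gamma\le C\rho^{\gamma/4}.
$$

The exceptional volume is therefore at most $C/\Lambda+C\rho^{\gamma/4}$ for $\rho\le\rho_0(\Lambda)$. Since $\Lambda$ is arbitrary, the proposition follows. ∎

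## 5. Proof of Theorem A

**(a)** Put $Z_\rho=X_\rho^++X_\rho^--1$. Then $0\le Z_\rho\le\min(X_\rho^+,X_\rho^-)$. Take regular times $t_1\le t<t'$ and apply Proposition 4 with $t_2=t'$. On $\delta$-pure cells, $Z_\rho(t')\le\delta$. On quiet cells, Lemma 1 gives $Z_\rho(t')\le Z_\rho(t)+C\rho$. Therefore

$$
\iint_{t_1<t<t'<T}\int_{\Omega'}\big(Z_\rho(t')-Z_\rho(t)\big)_+\le C\big(\delta+\rho+\omega(\rho)\big).
$$

This holds for entropy solutions, and uniformly for $\varepsilon\le\rho^2$. For fixed $\rho$ it passes to limit measures by weak lower semicontinuity. By (8), $Z_\rho\to\lambda_2$ as $\rho\to0$. Let $\rho\to0$ and then $\delta\to0$. Since $t_1$ and $\Omega'$ are arbitrary, (a) follows.

**(b)** Fix rationals $0<a'<a<b<T$, and let

$$
E=\{x\in\Omega':v(\cdot,x)\le f_+\text{ a.e. on }(a',b)\}.
$$

By the density theorem, the cells with $|q\cap E|\ge|q|/2$ cover $E$ up to volume $o(1)$. Fix a small dyadic $r$ with $2r^2<a-a'$. These cells satisfy (10) with $\delta=\frac12$. By Lemma 2 with $K=d+13$, all of them except for volume $o(1)$ are $+$quiet on $[a,b]$.

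Lemma 1 and (8) give $\lambda_1(t')\ge\lambda_1(t)$ a.e. on $E$, for almost all $a<t<t'<b$. Taking the union of the exceptional null sets over rational triples proves the assertion for $\lambda_1$. The assertion for $\lambda_3$ is symmetric.

**(c)** Fix a rational $t_1>0$ and a regular $t_2>t_1$. Put $W=\int_{t_1}^{t_2}(H^++H^-)\,dt$. On a quiet cell, $\int_qW\le2\rho^{12}|q|$. So Proposition 4 gives

$$
\int_{\Omega'}\min\big(W,X_\rho^+(t_2),X_\rho^-(t_2)\big)\le C\big(\delta+\rho^{12}\big)+\omega(\rho).
$$

In the limit, $\min(W,1-\lambda_1(t_2),1-\lambda_3(t_2))=0$ almost everywhere. If $t_2>\tau(x)$, then $W(x)>0$ for some rational $t_1$. This proves (c). ∎

## 6. Proof of Theorem B

**Lemma 5.** *For a limit measure, or an entropy solution with data $(u_0,v_0)$,*

$$
\operatorname*{ess\,lim}_{t\to0}\int_{E_i}(1-\lambda_i(t))\,dx=0,\qquad i=1,3.
$$

*Consequently $\lambda_2=0$ almost everywhere on $(0,T)\times(E_1\cup E_3)$.*

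*Proof.* Take $g=(\cdot-k)_+$ with $k\in(f_-,f_+)$, and let $G,\Phi$ vanish at $-\infty$. Since $G$ is nondecreasing and $G(\alpha_+)>0$, we have $1-\lambda_1\le C_k\langle G\rangle$. For $0\le\psi\in C_c^\infty(\Omega)$ and almost every $t$, (2) or (4) gives

$$
\int\langle G\rangle(t)\,\psi\le\int\big(G(u_0)+\kappa\Phi(v_0)\big)\psi+C_\psi t .
$$

The initial entropy vanishes on $\{u_0\le S_1(k),\ v_0\le k\}$. Let $t\to0$, then let $\psi$ tend in $L^1$ to the indicator of this set, and finally let $k\uparrow f_+$. This proves the case $i=1$, and $i=3$ is symmetric. The last assertion follows from Theorem A(a). ∎

The next lemma rests on the compensated compactness identity of [P1, PS, S]. Let $\nu=F_\#\mu$. By (3), this is the Young measure of $v^\varepsilon$.

**Lemma 6.** *Let $\mu$ be a limit measure with $\mu((\alpha_+,\beta_-))=0$ almost everywhere. At almost every point, one of the following holds:*

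1. *$\nu$ is a Dirac mass.*
2. *$\nu$ is carried by $\{f_-,f_+\}$, $\lambda_2>0$, and $\langle\mathrm{id}+\kappa F\rangle=U^*:=\frac23\alpha_++\frac13\beta_++\kappa f_+$.*

*Proof.* Let $g,h\in C^1$ and $\mathcal E_g=G+\kappa\,\Phi\circ F$. By (2) and (3), the time derivative of $G(u^\varepsilon)+\kappa\Phi(v^\varepsilon)$ is the divergence of an $L^2$-bounded field plus an $L^1$-bounded function. Its spatial mollifications at any fixed scale $r$ are therefore locally strongly precompact. Mollifying $h(v^\varepsilon)$ changes it by $O(r)$ in $L^2_{\rm loc}$, uniformly in $\varepsilon$. Hence

$$
\langle\mathcal E_g\,h(F)\rangle=\langle\mathcal E_g\rangle\langle h(F)\rangle\quad\text{a.e.} \tag{17}
$$

Disintegrate $\mu=\int\mu^k\,d\nu(k)$. By (17) and density, there is a set of $k$ of full $\nu$-measure on which $\int\mathcal E_g\,d\mu^k=\langle\mathcal E_g\rangle$ for all continuous $g$, and on which $\mu^k((\alpha_+,\beta_-))=0$. Suppose this set contains two points $k<k'$.

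If $k'>f_+$, a nonzero $g\ge0$ supported in $(\max(k,f_+),k')$ gives different integrals for $k$ and $k'$. So $k'\le f_+$, and likewise $k\ge f_-$.

Write $\mu^k=(1-l)\delta_{S_1(k)}+l\delta_{S_3(k)}$, and define $l'$ similarly. For $g\in C_c((f_-,f_+))$, with $\mathcal E_g$ vanishing at $-\infty$, a change of variables gives

$$
\int\mathcal E_g\,d\mu^k=\int_{f_-}^kg\,\big(S_1'+\kappa+l(S_3'-S_2')\big)+\int_k^{f_+}g\,l\,(S_1'-S_2').
$$

Comparing the densities for $k$ and $k'$ on $(k,k')$, we find

$$
l(S_1'-S_2')=S_1'+\kappa+l'(S_3'-S_2'). \tag{18}
$$

If $l=l'$, this says $(1-l)S_1'+lS_3'+\kappa=0$, which is impossible. So $l\ne l'$. The densities then differ on $(f_-,k)$ and on $(k',f_+)$, which forces $k=f_-$ and $k'=f_+$.

By (H), $S_1'\to\infty$ and $S_2'/S_1'\to-1$ at $f_+$, while $S_3'$ stays bounded. Thus (18) gives $2l=1+l'$. The same argument at $f_-$ gives $l=2l'$. Hence $\mu^{f_+}=\frac23\delta_{\alpha_+}+\frac13\delta_{\beta_+}$. If $\nu$ is not a Dirac mass, it charges $f_+$, so $\lambda_2>0$. Taking $g=1$ gives the value $U^*$. ∎

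For the cubic with $\kappa=0$, (18) holds with $l=\frac23$ and $l'=\frac13$. So (17) alone cannot exclude the second alternative. This case appears to be overlooked in [S, Lemma 4.1], which we do not use.

**Lemma 7.** *Let $(\delta_u,v)$ be an entropy solution with $u\notin[\alpha_+,\beta_-]$ almost everywhere. Then $\lambda=\mathbf 1_{\{u>\beta_-\}}$ satisfies*

$$
\int_{\Omega'}\operatorname{Var}_{(0,T)}\lambda(\cdot,x)\,dx<\infty .
$$

*Proof. Step 1: two entropies that detect the phase.* Fix $f_-<k_2<k_3<f_+$. We will choose $y\in(0,\frac13)$ and $k_1\in(f_-,k_2)$.

Let $A$ be the entropy $G(u)+\kappa\Phi(v)$ for a positive multiple of $g=(\cdot-k_3)_+$. Let $1-B$ be the entropy for a positive multiple of $g=-(k_1-\cdot)_+$. Normalize them so that $A=\lambda$ when $v\le k_3$, and $B=\lambda$ when $v\ge k_1$. Then

$$
0\le A-\lambda\le C(v-k_3)_+^2,\qquad0\le\lambda-B\le C(k_1-v)_+^2. \tag{19}
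$$

Explicitly,

$$
1-B=\frac{\int_u^\infty(k_1-F)_++\frac\kappa2(k_1-v)_+^2}{\int_{S_2(k_1)}^{S_3(k_1)}(k_1-F)} .
$$

As $k_1\downarrow f_-$, the denominator is comparable to $(k_1-f_-)^{3/2}$, and asymptotically half of it comes from each side of $\beta_-$. So, given $y$, we can choose $k_1$ such that

$$
B\ge\tfrac13\ \text{ on }\{\lambda=1\},\qquad B\ge\tfrac13\lambda-y-C(f_--v)_+^2\ \text{ everywhere}. \tag{20}
$$

*Step 2: mollification.* Let a bar denote convolution in $x$ with a standard mollifier supported in the ball of radius $r$. Let $e(t,x)$ be the mean of $|\nabla v(t)|^2$ over the ball of radius $r$ about $x$. By Poincaré's inequality, the mean of $(v-\bar v(t,x))^2$ over that ball is at most $Cr^2e$. By (4),

$$
\partial_t\bar A=j_A-\bar m_A,\qquad\partial_t\bar B=j_B+\bar m_B .
$$

Here $j_A,j_B$ are the mollified flux terms. The measures $m_A,m_B$ are nonnegative. They are finite on $(0,T)\times\Omega''$ for each $\Omega''\Subset\Omega$, because the entropies are bounded.

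We always have $|j_A|+|j_B|+|\partial_t\bar U|\le C\sqrt e/r$. The fluxes are multiples of $(v-k_3)_+\nabla v$ and $(k_1-v)_+\nabla v$. So Poincaré's inequality and (19) also give

$$
|j_A|\le Ce\ \text{ if }\bar v\le k_3,\qquad|j_B|\le Ce\ \text{ if }\bar v\ge k_1,\qquad|\bar A-\bar B|\le Cr\sqrt e\ \text{ if both hold}. \tag{21}
$$

*Step 3: gluing.* Put $U_1(v)=S_1(\min(v,f_+))+\kappa\min(v,f_+)$. Then $|U-U_1(v)|\le C_1\lambda$, with $C_1$ independent of $y$ and $k_1$. Fix a small $\sigma>0$ and a smooth $\theta:\mathbb R\to[0,1]$ that vanishes below $U_1(k_2)+2\sigma$ and equals $1$ above $U_1(k_3)-2\sigma$. Define

$$
Y=(1-\theta(\bar U))\bar A+\theta(\bar U)\bar B\ \ge\ \bar B .
$$

Since $v\ge f_-$ on $\{\lambda=1\}$, we have $\bar\lambda\cdot\overline{(f_--v)_+^2}\le Cr^2e$. Mollify the second inequality in (20) and multiply by $\bar\lambda$. This shows that $Y\le y$ implies $\bar\lambda^2\le6y+Cr^2e$. We can therefore choose $y$, then $k_1$, then $e_0>0$, so that

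$$
Y\le y\ \text{ and }\ r^2e\le e_0\quad\Longrightarrow\quad|\bar U-U_1(\bar v)|\le\sigma. \tag{22}
$$

The derivative $\partial_tY$ is the sum of a measure dominated by $\bar m_A+\bar m_B$ and the function

$$
j=(1-\theta)j_A+\theta j_B+\theta'\,\partial_t\bar U\,(\bar B-\bar A).
$$

We claim that $|j|\le Ce$ on $\{Y\le y\}$. If $r^2e>e_0$, this follows from $\sqrt e/r\le Ce$. Otherwise (22) applies. It gives $\theta=\theta'=0$ when $\bar v\le k_2$, and $\theta=1$, $\theta'=0$ when $\bar v\ge k_3$. The claim then follows from (21).

Take $\Psi\in C^1(\mathbb R)$ with $\Psi(0)=0$ and $\Psi=1$ on $[y,\infty)$. By the chain rule in $BV$,

$$
\int_{\Omega'}\operatorname{Var}_{(0,T)}\Psi(Y)\,dx\le C\int_0^T\!\!\int_{\Omega'}\big(e+\bar m_A+\bar m_B\big)\le C,
$$

uniformly for small $r$.

As $r\to0$, $Y$ converges in $L^1$ to $(1-\theta(U))A+\theta(U)B$. This limit is $0$ where $\lambda=0$, and it is at least $\frac13$ where $\lambda=1$. Hence $\Psi(Y)\to\lambda$, and lower semicontinuity of the variation proves the lemma. ∎

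*Proof of Theorem B.* Let $\mu$ be a limit measure. Since $|E_2|=0$, Lemma 5 gives $\lambda_2=0$. By Lemma 6, $\nu$ is a Dirac mass almost everywhere. So $v^\varepsilon$ converges strongly, and the limit is an entropy solution with data $(u_0,v_0)$.

Now take any entropy solution with these data, and a typical $x\in E_i$, $i\in\{1,3\}$. On $(0,\tau(x))$, the fraction $\lambda_i$ is nondecreasing by Theorem A(b), and it starts from $1$ by Lemma 5. Hence it equals $1$ there. After $\tau(x)$, Theorem A(c) applies. Thus $\lambda_1=1$ or $\lambda_3=1$ almost everywhere.

It follows that $\mu=\delta_u$, with $u\notin[\alpha_+,\beta_-]$ and $v=F(u)$. This proves (i). A bounded sequence whose Young measure is a Dirac mass converges strongly, which gives the convergence of $u^\varepsilon$.

By Lemma 7, $\lambda(\cdot,x)$ has finitely many jumps for almost every $x$. Lemma 5 identifies its initial value. Suppose $\lambda=0$ on a maximal interval $(t_j,t_{j+1})$. Then $v\le f_+$ there. If $v\le f_+$ held on a longer interval $(t_j,t)$, Theorem A(b) would forbid the jump at $t_{j+1}$. The case $\lambda=1$ is symmetric. This proves (ii). ∎

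## 7. Proof of Theorem C

We use (R) through the following consequence.

**(R′)** *There are no sets $A_n\subset E_2$ with $\inf_n|A_n|>0$ and numbers $h_n\to0$ such that $|u_0(x)-u_0(y)|\le h_n^\vartheta$ for all $x,y\in A_n$ with $|x-y|<h_n$.*

Indeed, cover $\Omega$ by $O(h_n^{-d})$ disjoint cubes of diameter less than $h_n$. By Cauchy–Schwarz, the pairs of points of $A_n$ lying in a common cube have measure at least $ch_n^d|A_n|^2$. This contradicts (R).

**Step 1: trajectories that stay in the unstable zone.** Suppose $\mu$ charges $(\alpha_+,\beta_-)$ on a set of positive measure. By Lemma 5, this set lies in $(0,T)\times E_2$. So there are a compact interval $I\subset(\alpha_+,\beta_-)$ and a set $\Omega'$ such that, for small $\varepsilon$ in the sequence,

$$
|\{(t,x)\in(0,T)\times(E_2\cap\Omega'):u^\varepsilon(t,x)\in I\}|\ge c>0 .
$$

For each $x$, discard the first $c_1=c/(2|\Omega|)$ units of time spent in $I$. By Fubini's theorem, there are a time $t_2=t_2(\varepsilon)$ and a set $A_\varepsilon\subset E_2\cap\Omega'$, with $|A_\varepsilon|\ge c_2:=c/(2T)$, such that

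$$
u^\varepsilon(t_2,x)\in I,\qquad|\{t<t_2:u^\varepsilon(t,x)\in I\}|\ge c_1\qquad(x\in A_\varepsilon). \tag{23}
$$

Let $t_1\in(0,c_1/2)$ be a constant, to be chosen in Step 2. Take the dyadic $\rho$ with $\rho^2/4<\varepsilon\le\rho^2$. Put $\delta=c_2/(8|\Omega|)$, and choose $\varphi$ so that $\varphi\ge1$ outside a subset of the unit cube of measure $\delta$.

For small $\rho$ we have $\chi^\pm_\rho=1$ on $I$. Hence a cell that is $\delta$-pure at $t_2$ satisfies $|q\cap A_\varepsilon|\le2\delta|q|$. By Proposition 4, for small $\varepsilon$ a part of $A_\varepsilon$ of measure at least $c_2/2$ lies in cells that are quiet on $[t_1,t_2]$.

On $J^+$ we have $F>f_+-s$, and on $J^-$ we have $F<f_-+s$. The first equation in (1) therefore gives

$$
\partial_t\chi_\rho^\pm(u^\varepsilon)\le\frac{s+P^\pm}{\varepsilon|J^\pm|}\le C\rho^{-5}(\rho^6+P^\pm).
$$

By (9), on a quiet cell,

$$
\int_q\int_{t_1}^{t_2}\big(\partial_t\chi_\rho^\pm(u^\varepsilon)\big)_+\le C\rho|q| .
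$$

A trajectory that ends in $I$, and on which $\chi_\rho^+$ or $\chi_\rho^-$ vanishes at some time in $[t_1,t_2]$, contributes at least $1$ to the inner integral. Such trajectories have total measure $O(\rho)$. We obtain $A'_\varepsilon\subset A_\varepsilon$ with $|A'_\varepsilon|\ge c_2/4$ and

$$
\alpha_+-C\rho^3\le u^\varepsilon(t,x)\le\beta_-+C\rho^3\qquad(t_1\le t\le t_2,\ x\in A_\varepsilon'). \tag{24}
$$

**Step 2: such trajectories must start close together.** Standard elliptic estimates ($\kappa=0$) or parabolic estimates ($\kappa=1$, $v_0$ Lipschitz) give $\|\nabla v^\varepsilon\|_\infty\le C/\varepsilon$. For $x,y\in A_\varepsilon'$, the difference $z(t)=u^\varepsilon(t,x)-u^\varepsilon(t,y)$ thus satisfies

$$
|\varepsilon z'+a(t)z|\le C|x-y|/\varepsilon,
$$

where $a(t)$ is the mean of $F'$ between the two values.

We always have $a\le L$ for a constant $L$. On $[t_1,t_2]$, (24) gives $a\le C\rho^3\le C\varepsilon$. If in addition $u^\varepsilon(t,x)\in I$, then $a\le-c_3<0$ for small $\varepsilon$, with $c_3$ depending only on $F$ and $I$.

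Put $c_4=c_1c_3/2$. By (23),

$$
\int_0^ta\le Lt_1+C\varepsilon\quad(t\le t_2),\qquad\int_0^{t_2}a\le Lt_1-c_4+C\varepsilon .
$$

Solving backwards from $t_2$, we get

$$
|u_0(x)-u_0(y)|\le Ce^{Lt_1/\varepsilon}\big(e^{-c_4/\varepsilon}+\varepsilon^{-2}|x-y|\big).
$$

Choose $t_1$ with $Lt_1<(1-\vartheta)c_4$, and let $h=e^{-c_4/\varepsilon}$. For $|x-y|<h$ and small $\varepsilon$, the right side is at most $h^\vartheta$. This contradicts (R′). Hence $\mu((\alpha_+,\beta_-))=0$ almost everywhere.

**Step 3: strong convergence.** Let $v=\langle F\rangle$ and $U=\langle\mathrm{id}\rangle+\kappa v$. Let $\Gamma\subset\Omega_T$ be the set where $\nu$ is carried by $\{f_-,f_+\}$.

We first show that $\nabla v=0$ almost everywhere on $\Gamma$. Take $b\in C^1$ with $b(f_\pm)=0$ and $b'(f_\pm)=1$. The weak limit of $b(v^\varepsilon)$ in $L^2(0,T;H^1)$ vanishes on $\Gamma$, so its gradient vanishes almost everywhere on $\Gamma$. Moreover,

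$$
\nabla v^\varepsilon-\nabla b(v^\varepsilon)=(1-b'(v^\varepsilon))\nabla v^\varepsilon\to0\quad\text{in }L^1(\Gamma).
$$

Together these give $\nabla v=0$ on $\Gamma$.

Let $\Sigma$ be the set where $\nu$ is not a Dirac mass, and let $\Sigma_t$ be its time slices. By Lemma 6, $\lambda_2>0$ and $U=U^*$ on $\Sigma$. By Lemma 5, $\Sigma_t\subset E_2$ up to a null set.

For almost every $(t,x)\in\Sigma$, Theorem A(a) gives $\lambda_2(t',x)>0$ for almost all $t'<t$. By Step 2, $\mu_{t',x}$ then has an atom at a turning point. By Lemma 6, $(t',x)\in\Gamma$.

For almost every $t$, the function $V=\int_0^tv\,dt'$ therefore has $\nabla V=0$ almost everywhere on $\Sigma_t$. It also satisfies

$$
\Delta V=U(t)-u_0-\kappa v_0\in L^\infty,
$$

so $V\in H^2_{\rm loc}$. Hence $\Delta V=0$ almost everywhere on $\Sigma_t$. On that set $u_0$ coincides almost everywhere with the Lipschitz function $U^*-\kappa v_0$, and (R′) forces $|\Sigma_t|=0$. Thus $\nu$ is a Dirac mass almost everywhere, and $v^\varepsilon$ converges strongly.

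**Step 4: Brownian perturbations.** For $u_0=u_*+\sigma\mathcal B(x_1)$, the difference $u_0(x)-u_0(y)$ is Gaussian with variance $\sigma^2|x_1-y_1|$. So

$$
\mathbb P\big(|u_0(x)-u_0(y)|\le h^{3/4}\big)\le Ch^{3/4}|x_1-y_1|^{-1/2}.
$$

Take $\vartheta=\frac34$ and replace $E_2$ by $\Omega$ in (R). The resulting quantity has expectation at most $Ch^{1/4}$, which is summable over $h=2^{-n}$. It therefore tends to zero almost surely along this sequence. For $2^{-n-1}<h\le2^{-n}$, it is at most $2^d$ times its value at $2^{-n}$. Hence (R) holds almost surely. ∎
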